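\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ts}{\widetilde{\mathfrak{s}}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\B}{\mathcal{B}^*}
\newcommand{\tB}{\widetilde{\mathcal{B}}^*}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\setlength\parskip{0.5em plus 0.1em minus 0.2em}

\title[The simple type conjecture for $b_1>0$]{The simple type conjecture for $4$-manifolds with positive first Betti number}
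\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the Seiberg--Witten simple type conjecture for every closed, oriented, smooth $4$-manifold with $b_+>1$ and $b_1>0$. More generally, for any spin$^c$-structure we show that the integral invariants involving a positive power of the degree $2$ generator vanish, except possibly when that power is paired with the top exterior power of $H_1$. Outside this one degree, this extends Baraglia's mod $2$ vanishing theorem for spin structures to integer coefficients and to all spin$^c$-structures. The remaining degree is equivalent to the conjecture for $b_1=0$, which we do not settle. We also obtain a sharp bound on the dimension of the moduli space of a basic class in terms of the Alexander module of the fundamental group.

The proof compares the invariants of a $4$-manifold with those of its cyclic covers of large prime degree, using localisation in equivariant cohomology. The invariants of the covers which arise in this way vanish by the higher type adjunction inequality.
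\end{abstract}

\maketitle

\section{Introduction}

The numerical Seiberg--Witten invariant of a spin$^c$-structure is the integral of a power of a degree $2$ class over a moduli space. The {\em simple type conjecture} \cite[Conjecture 1.6.2]{km} predicts that when $b_+>1$ this integral vanishes whenever the moduli space has positive dimension. It is known under various hypotheses on the smooth structure, for instance for symplectic $4$-manifolds \cite{tau2}. The results which apply to every smooth structure on a given topological $4$-manifold have so far been congruences. Bauer and Furuta \cite{bf} proved divisibility theorems when $b_1=0$. Kato, Nakamura and Yasui \cite{kny} proved the conjecture mod $2$ when $b_+-b_1>1$, $b_+ - b_1 \equiv 3 \pmod 4$ and a condition on cup products holds. With Kishimoto they bounded the dimension for classes whose invariant is non-zero mod $p$ \cite{kkny}. Baraglia \cite{bar} determined the mod $2$ invariants of all spin structures and found that they satisfy the conjecture.

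In this paper we prove the conjecture over the integers, for all spin$^c$-structures, on every $4$-manifold with $b_1>0$. We deduce this from a vanishing theorem for the full invariant, in which classes from $H_1$ may also be integrated.

\subsection{Main results}

Throughout, $X$ is a closed, connected, oriented, smooth $4$-manifold with $b_+(X)>0$, and $\s$ is a spin$^c$-structure on $X$ with first Chern class $c(\s)$. Let $H_X = H_1(X;\Z)/\mathrm{torsion}$ and $\mathbb{A}(X) = \wedge^* H_X \otimes \Z[x]$, where $\deg(x)=2$. The Seiberg--Witten invariant is a homomorphism
\[
SW_{X,\s} : \mathbb{A}(X) \to \Z,
\]
which depends on one of two chambers if $b_+(X)=1$. It is supported in degree $n(X,\s)$, the expected dimension of the moduli space:
\[
n(X,\s) = d(X,\s) + b_1(X), \qquad d(X,\s) = \frac{c(\s)^2 - \sigma(X)}{4} - b_+(X) - 1.
\]
The same information is carried by the classes
\[
SW_m(X,\s) \in \wedge^{2m-d(X,\s)} H_X \cong H^{2m-d(X,\s)}(Pic^{\s}(X);\Z), \qquad m \ge 0,
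\]
defined by $z \wedge SW_m(X,\s) = SW_{X,\s}(x^m z)\, vol$ for $z$ of complementary degree, where $vol$ is a generator of $\wedge^{b_1(X)}H_X$. The main theorem of \cite{bar} says that for a spin structure $SW_m(X,\s) \equiv 0 \pmod 2$ for all $m>0$, and it gives a formula for $SW_0(X,\s)$ mod $2$.

Our result involves one invariant of the fundamental group. Suppose $b_1(X)>0$ and let $X^{ab} \to X$ be the covering with deck group $H_X$. Define $\rho(X)$ to be the rank of the Alexander module $H_1(X^{ab};\Z)$ over $\Z[H_X]$. Equivalently, $\rho(X)$ is the first Betti number of $X$ twisted by a generic character $H_X \to \C^*$. One has $0 \le \rho(X) \le b_1(X)-1$. Free abelian groups attain the lower bound and free groups the upper bound.

\begin{theorem}\label{thm:main}
Let $X$ be a closed, connected, oriented, smooth $4$-manifold with $b_+(X)>0$ and $b_1(X)>0$, and let $\s$ be any spin$^c$-structure. Whenever $SW_{X,\s}(x^m z) \neq 0$ with $z \in \wedge^k H_X$, one of the following holds:
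\begin{itemize}
\item[(1)] $m=0$ and $k \le \rho(X)$,
\item[(2)] $k = b_1(X) = \rho(X)+1$.
\end{itemize}
If $b_+(X)=1$, the assertion is that this is true in at least one of the two chambers.
\end{theorem}

\begin{corollary}\label{cor:simple}
Let $b_+(X)>1$ and let $\s$ be any spin$^c$-structure. Then $SW_m(X,\s)=0$ in integral cohomology for every $m>0$ with $2m \neq d(X,\s)$. If $b_1(X)>0$, then $SW_{X,\s}(x^m)=0$ for all $m>0$. Thus the simple type conjecture holds for all $4$-manifolds with $b_1>0$.
\end{corollary}

For spin structures the invariants are independent of the chamber, and we obtain an integral form of Baraglia's vanishing theorem.

\begin{theorem}\label{thm:spin}
Let $b_+(X)>0$ and let $\s$ be a spin structure.
\begin{itemize}
\item[(1)] For $m>0$ we have $SW_m(X,\s)=0$ in integral cohomology, except possibly when all of the following hold:
\[
b_+(X) \equiv 3 \!\!\pmod 4, \qquad 2m = -\frac{\sigma(X)}{4} - b_+(X) - 1,
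\]
and either $b_1(X)=0$ or $\rho(X)=b_1(X)-1$. There is no exception if $b_+(X) \le 6$.
\item[(2)] If $b_1(X)>0$ and $\rho(X) \le b_1(X)-2$, then $SW_0(X,\s)=0$ unless
\[
b_1(X) - \rho(X) \le b_+(X)+1+\frac{\sigma(X)}{4}.
\]
\end{itemize}
\end{theorem}

In the exceptional case of (1) the invariant is an integer, which is even by \cite[Theorem 1.1]{bar}. We have nothing to add to that.

Mild topological hypotheses exclude the second alternative of Theorem \ref{thm:main}. Call $\s$ {\em basic} if $SW_{X,\s}$ is not identically zero.

\begin{corollary}\label{cor:bound}
Let $b_+(X)>1$ and $b_1(X)>0$. Suppose that $b_+(X)$ is even or that $\rho(X) \le b_1(X)-2$. The latter holds, for example, if the cup product $H^1(X;\Q) \otimes H^1(X;\Q) \to H^2(X;\Q)$ is non-zero. Then:
\begin{itemize}
\item[(1)] $SW_m(X,\s)=0$ for all $\s$ and all $m>0$.
\item[(2)] Every basic $\s$ satisfies $n(X,\s) \le \rho(X)$.
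\item[(3)] If $\Sigma \subset X$ is a closed, connected, oriented, embedded surface with $[\Sigma]^2<0$ whose genus $g$ satisfies $2g>\rho(X)$, then every basic $\s$ satisfies
\[
|\langle c(\s),[\Sigma]\rangle| + [\Sigma]^2 \le 2g-2.
\]
\end{itemize}
\end{corollary}

In particular, if $b_1(X) \ge 2$ and $\rho(X)=0$, then every basic spin$^c$-structure has $n(X,\s)=0$, which is the strong simple type condition of Ozsv\'ath and Szab\'o \cite{os1}. This applies when $b_1(X) \ge 2$ and $X$ fibres over the circle or has abelian fundamental group.

The next result shows that Theorem \ref{thm:main} is optimal apart from one question, and identifies that question.

\begin{proposition}\label{prop:sharp}
Fix $b \ge 1$ and consider $4$-manifolds with $b_+>1$ and $b_1=b$.
\begin{itemize}
\item[(1)] Alternative (1) of Theorem \ref{thm:main} occurs for all values $0 \le k \le \rho < b$, and alternative (2) occurs with $m=0$.
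\item[(2)] Alternative (2) occurs with $m>0$ if and only if the simple type conjecture fails for some $4$-manifold with $b_1=0$.
\end{itemize}
\end{proposition}

We do not prove the conjecture for $b_1=0$. Our method needs cyclic covers of arbitrarily large degree and gives nothing in that case. Combining Corollary \ref{cor:simple} with the known mod $2$ result for $b_1=0$ does, however, give the following, with no hypothesis on $b_1$ or on cup products.

\begin{corollary}\label{cor:mod2}
If $b_+(X) \not\equiv 1 \pmod 4$, then $SW_m(X,\s) \equiv 0 \pmod 2$ for every spin$^c$-structure $\s$ and every $m>0$.
\end{corollary}

\subsection{Outline of the proof of the main results}

Fix a primitive class $a \in H^1(X;\Z)$ and let $\tX \to X$ be the associated cyclic cover of prime degree $p$.
\begin{itemize}
\item[(1)] For large $p$, the fixed set of $\Z_p$ on the configuration space of $\tX$ is the configuration space of $X$, for a single spin$^c$-structure.
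\item[(2)] Localisation in equivariant cohomology then gives congruences mod $p$ between the invariants of $\tX$ and $X$. The simplest of these is $SW_{\tX,\ts}(x^{pm}) \equiv \pm SW_{X,\s}(x^m)$.
\item[(3)] There is a homologically essential surface in $X$ of non-negative square which lifts to all of these covers. The adjunction inequality of Ozsv\'ath and Szab\'o \cite{os2} shows that the invariant of $\tX$ vanishes on multiples of $x^g$, where $g$ is the genus of this surface. The point is that $g$ does not depend on $p$.
\item[(4)] Hence for $m>0$ the integer $SW_{X,\s}(x^m)$ is divisible by all large primes, so it is zero. The same applies after multiplying $x^m$ by classes in $\ker(a) \subset H_X$.
\item[(5)] A loop on which $a$ equals $1$ does not lift to a loop. We can still treat it when it is accompanied by a class coming from the torsion of the Alexander module, and the pair then contributes a factor $x^{p-1}$ on the cover. This yields the bound involving $\rho(X)$.
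\end{itemize}

Congruences between the invariants of a $4$-manifold and those of a quotient are due to Ruan and Wang \cite{rw}, Nakamura \cite{nak} and Baraglia \cite{bar2}. We need a version in arbitrary dimension which includes classes of odd degree, and we prove it here. The equivariant classes in (2) and (4) are modelled on Steenrod's construction of the reduced powers. Also closely related are the formulas of Fr\o yshov \cite[Theorem 7]{fro} and, in Heegaard Floer theory over $\Z_2$, of Zemke \cite{zem}. They express invariants of a $4$-manifold with a suitable non-separating hypersurface as Lefschetz numbers on reduced Floer homology. From that viewpoint, step (4) corresponds to the vanishing of the trace of a nilpotent operator. We do not use these formulas.

\subsection{Structure of the paper}

Section \ref{sec:sw} sets up notation and states the results of Ozsv\'ath and Szab\'o that we use. Section \ref{sec:cover} contains the localisation argument, and Section \ref{sec:formula} derives the covering formula from it. Theorem \ref{thm:main} is proved in Section \ref{sec:vanish}. The remaining results are deduced in Section \ref{sec:cons}.

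\section{Seiberg--Witten invariants and embedded surfaces}\label{sec:sw}

We refer to \cite{km} for the standard facts in this section. Fix a metric on $X$ and a smooth spin$^c$-connection $A_0$. Let $\mathcal{C}^*$ be the space of pairs $(A_0 + 2\pi i b, \Phi)$ of class $L^2_3$, where $b$ is a real $1$-form and $\Phi$ is a positive spinor which is not identically zero. The group $\mathcal{G}$ of $L^2_4$ maps $u : X \to S^1$ acts freely on $\mathcal{C}^*$ by $(b,\Phi) \mapsto (b - (2\pi i)^{-1}u^{-1}du, u\Phi)$. The quotient $\B$ is a connected Hilbert manifold.

The Seiberg--Witten equations perturbed by a self-dual $2$-form $\eta$ define a section $\Psi$ of a Hilbert bundle $\mathcal{E} \to \B$, with zero set $\M$. We normalise $\eta$ as in \cite{os2} and let $w(\eta)$ be the harmonic self-dual part of $\eta - 2\pi c(\s)$. If $w(\eta) \neq 0$, there are no reducible solutions and $\M$ is compact. When $b_+(X)=1$, the chambers are the two components of $\{ \kappa \in H^2(X;\R) \setminus \{0\} : \kappa^2 \ge 0\}$, and $\eta$ computes the invariant in the chamber containing $w(\eta)$.

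For $c \in \mathcal{C}^*$, the linearised equations together with the gauge fixing condition form an elliptic operator $D_c$ of index $n(X,\s)$. At a point of $\M$ it has the same kernel and cokernel as the derivative of $\Psi$. The determinant line bundle $\det(D) \to \B$ is trivial and we fix an orientation of it. For generic $\eta$, the space $\M$ is then a closed oriented manifold.

There is an isomorphism $\mathbb{A}(X) \cong H^*(\B;\Z)$, which we regard as an identification. The class $x$ is the first Chern class of the line bundle $L_y = \mathcal{C}^* \times_{\mathcal{G}} \C$, where $y \in X$ is any point and $u$ acts on $\C$ by $u(y)$. Given $\gamma \in H_X \subset H_1(X;\R)$, choose a smooth $1$-cycle $C$ with real coefficients representing it. Gauge transformations change $b$ by closed forms with integral periods, so there is a well-defined map
\[
h_C : \B \to \R/\Z, \qquad h_C[b,\Phi] = \int_C b.
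\]
The class $\gamma \in H^1(\B;\Z)$ is the pullback of the generator under $h_C$. Finally, $SW_{X,\s}(\theta) = \langle \theta, [\M] \rangle$. Other sign conventions for $x$ and $\gamma$ would not affect our results.

We will use the following three theorems of Ozsv\'ath and Szab\'o. The first is the special case of their higher type adjunction inequality in which the class inserted is a power of $x$. Surfaces are closed, connected, oriented and smoothly embedded.

\begin{theorem}[{\cite[Theorem 1.4]{os2}}]\label{thm:adj}
Let $\Sigma \subset X$ be a surface of genus $g>0$ representing a non-torsion class, with $[\Sigma]^2 \ge 0$ and $[\Sigma]^2 - \langle c(\s),[\Sigma]\rangle \ge 0$. If $b_+(X)=1$, use the chamber containing the Poincar\'e dual of $[\Sigma]$. If $SW_{X,\s}(x^N\theta) \neq 0$ for some $\theta \in \mathbb{A}(X)$, then
\[
[\Sigma]^2 - \langle c(\s),[\Sigma]\rangle + 2N \le 2g-2.
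\]
In particular, $SW_{X,\s}$ vanishes on the ideal generated by $x^g$.
\end{theorem}

The other two are needed only in Section \ref{sec:cons}.

\begin{theorem}[{\cite[Proposition 2.2]{os2}}]\label{thm:surgery}
Let $b_+(X)>1$ and let $X'$ be obtained from $X$ by surgery on a null-homologous embedded $2$-sphere. Let $\gamma \in H_{X'}$ be the class of the new circle and let $\s'$ be the spin$^c$-structure which agrees with $\s$ away from the surgery. Then $SW_{X',\s'}(\theta\gamma) = \pm SW_{X,\s}(\theta)$ for all $\theta \in \mathbb{A}(X)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{os1}}]\label{thm:rel}
Let $b_+(X)>1$ and let $\Sigma \subset X$ be a surface of genus $g>0$ with $[\Sigma]^2<0$. If $\s$ is basic and $[\Sigma]^2 - \langle c(\s),[\Sigma]\rangle \ge 2g$, then $\s - PD[\Sigma]$ is basic.
\end{theorem}

\section{Cyclic covers and $\Z_p$-symmetry}\label{sec:cover}

Let $a \in H^1(X;\Z)$ be primitive and let $p = 2r+1$ be an odd prime which does not divide the order of the torsion subgroup of $H^2(X;\Z)$. Let $\pi : \tX \to X$ be the connected $p$-fold cyclic cover determined by $a$ mod $p$. Its deck group $G \cong \Z_p$ has a generator $t$ corresponding to loops on which $a$ equals $1$. Set $\zeta = e^{2\pi i/p}$.

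Fix a generic perturbation $\eta$ on $X$ with $w(\eta) \neq 0$. Pull back the metric, $\s$, $A_0$ and $\eta$ to $\tX$, and mark the resulting objects with a tilde. The group $G$ acts on $\ts$, on $\tB$ and on $\widetilde{\mathcal{E}}$, and the section $\widetilde{\Psi}$ is equivariant. Since $w(\pi^*\eta) = \pi^*w(\eta) \neq 0$, the moduli space $\tM$ is compact. It need not be regular. If $b_+(\tX)=1$, then $SW_{\tX,\ts}$ will always mean the invariant in the chamber of $\pi^*\eta$. Write $n = n(X,\s)$.

\begin{lemma}\label{lem:fixed}
Pullback is a diffeomorphism from $\B$ onto the fixed set of $G$ in $\tB$. Over the fixed set, the invariant part of $\widetilde{\mathcal{E}}$ is $\mathcal{E}$, and $\widetilde{\Psi}$ restricts to $\Psi$.
\end{lemma}
\begin{proof}
Pullback clearly takes values in the fixed set. If $u \cdot \pi^*c = \pi^*c'$, then $t^*u$ satisfies the same equation. The gauge group acts freely, so $t^*u=u$ and $u$ descends to $X$. This proves injectivity.

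Let $[c] \in \tB$ be fixed, and choose the representative $c$ so that $d^*b=0$. There is a gauge transformation $u$ with $u \cdot t^*c = c$. It is harmonic, hence smooth. The automorphism $u \circ t^*$ of $\ts$ fixes $c$. Its $p$-th power is a gauge transformation fixing $c$ and is therefore trivial. So we have a second action of $G$ on $\ts$, and $c$ descends to the quotient, which is a spin$^c$-structure $\s \otimes L$ on $X$ with $\pi^*L$ trivial. Applying the transfer gives $p\,c_1(L)=0$, so $L$ is trivial by our choice of $p$. An isomorphism $\s \otimes L \cong \s$ pulls back to a gauge transformation taking $c$ to the pullback of an element of $\mathcal{C}^*$. This proves surjectivity.

Finally, the standard slice through $\pi^*c$ is $G$-invariant. Invariant forms and spinors on $\tX$ are exactly the pullbacks from $X$, so the fixed part of this slice is the slice through $c$. The same observation gives the statements about $\widetilde{\mathcal{E}}$ and $\widetilde{\Psi}$.
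\end{proof}

\begin{lemma}\label{lem:index}
Over $\B$ there is a decomposition $\widetilde{D} = D \oplus D_1 \oplus \dots \oplus D_r$, where $D_j$ is a family of complex linear elliptic operators of complex index $n$ on whose domain and target $t$ acts by $\zeta^j$. In particular $n(\tX,\ts)=pn$.
\end{lemma}
\begin{proof}
The direct image of the trivial real line bundle on $\tX$ is $\R \oplus K_1 \oplus \dots \oplus K_r$, where $K_j$ is a flat Hermitian line bundle on which $t$ acts by $\zeta^j$. Take $D_j = D \otimes_{\R} K_j$. By the index theorem, twisting by a flat line bundle does not change the index.
\end{proof}

From here to the end of Section \ref{sec:formula}, cohomology has coefficients in $\Z_p$. Let $v \in H^2_G(pt)$ be the Euler class of the character $t \mapsto \zeta$. The Euler class of the representation $\R[G]/\R$ is
\[
\varepsilon = r!\, v^r \in H^{p-1}_G(pt).
\]
Wilson's theorem gives $(r!)^2 = \pm 1$ in $\Z_p$, so $\varepsilon^2 = \pm v^{p-1}$. Since $G$ acts trivially on $\B$, we have $H^*_G(\B) = H^*(\B) \otimes H^*_G(pt)$. For $\Theta \in H^*_G(\tB)$, let $\Theta_0 \in H^*(\tB)$ denote the underlying non-equivariant class.

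\begin{definition}
A class $\Theta \in H^{pk}_G(\tB)$ is a {\em lift} of $\theta \in H^k(\B)$ if
\[
\Theta|_{\B} = \pm \varepsilon^k \theta \quad \text{modulo} \quad H^{>k}(\B) \otimes H^*_G(pt).
\]
\end{definition}

A product of lifts is a lift of the product.

\begin{proposition}\label{prop:loc}
If $\Theta$ is a lift of $\theta$, then $SW_{\tX,\ts}(\Theta_0) = \pm SW_{X,\s}(\theta)$ in $\Z_p$.
\end{proposition}
\begin{proof}
We may assume that $\theta$ has degree $n$, as otherwise both sides vanish. We first replace $\widetilde{\Psi}$ by a finite dimensional equivariant model, in the manner of \cite{bru,ruan}.

Since $\tM$ is compact, there are smooth sections $\sigma_1,\dots,\sigma_l$ of $\widetilde{\mathcal{E}}$ which span the cokernel of the derivative of $\widetilde{\Psi}$ at each point of $\tM$. Let $W = \R[G]^l$ and let $\lambda : \tB \times W \to \widetilde{\mathcal{E}}$ be the equivariant bundle map taking the $i$-th generator to $\sigma_i$. The section $(c,\xi) \mapsto \widetilde{\Psi}(c) - \lambda_c(\xi)$ is transverse to zero along $\tM \times \{0\}$. So a small invariant neighbourhood $N$ of $\tM \times \{0\}$ in its zero set is a $G$-manifold of dimension $p(n+l)$. The projections $N \to \tB$ and $s : N \to W$ are equivariant, and $s^{-1}(0) = \tM$. At $c \in \tM$ we have an exact sequence
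\begin{equation}\label{equ:exact}
0 \to \ker \widetilde{D}_c \to T_cN \to W \to \operatorname{coker} \widetilde{D}_c \to 0.
\end{equation}
Orientations of $W$ and of $\det(\widetilde{D})$ orient $N$. The group $G$ preserves these orientations, because it has odd order and $\tB$ is connected.

Let $\tau \in H^{pl}_G(W, W \setminus \{0\})$ be the Thom class. Then $s^*\tau$ is supported on the compact set $\tM$, and
\begin{equation}\label{equ:model}
SW_{\tX,\ts}(\Theta_0) = \int_N \Theta\, s^*\tau \in H^0_G(pt) = \Z_p.
\end{equation}
Indeed, the integral has degree zero, so it can be computed non-equivariantly. Move $\pi^*\eta$ along a short path to a generic perturbation, keeping $\lambda$ fixed. This gives a cobordism of pairs $(N,s)$ with compact zero set. At its far end $s$ is transverse to zero, and its zero set is a regular moduli space for $\tX$. This proves (\ref{equ:model}).

Let $F = N^G$. By Lemma \ref{lem:fixed}, $F \subset \B \times W^G$, and $s$ restricts to a map $s_F : F \to W^G$ with zero set $\M$. Taking invariants in (\ref{equ:exact}) and using that $\eta$ is generic, we see that $s_F$ is transverse to zero. We may shrink $N$ so that every component of $F$ meets $\M$. The normal bundle of $F$ splits as $\nu = \nu_1 \oplus \dots \oplus \nu_r$, where $\nu_j$ is a complex vector bundle on which $t$ acts by $\zeta^j$. By (\ref{equ:exact}) and Lemma \ref{lem:index}, each $\nu_j$ has rank $n+l$. Therefore
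\[
e_G(\nu) = \varepsilon^{n+l} \quad \text{modulo} \quad H^{>0}(F) \otimes H^*_G(pt),
\]
and this class becomes invertible when $v$ is inverted.

Orient $F$ using the orientation of $N$ and the complex orientation of $\nu$. The operators $D_j$ are complex linear, so the orientation of $\det(\widetilde{D})$ induces an orientation of $\det(D)$ over all of $\B$. This is the orientation of $\det(D)$ which gives our orientation of $F$. As $\B$ is connected, it agrees with the one fixed in Section \ref{sec:sw} up to a single overall sign. Hence, writing $\tau'$ for the Thom class of $W^G$,
\begin{equation}\label{equ:down}
\int_F \theta\, s_F^*\tau' = \pm SW_{X,\s}(\theta).
\end{equation}

For a compactly supported class $\alpha$ on $N$, the localisation formula reads
\[
\int_N \alpha = \int_F \frac{\alpha|_F}{e_G(\nu)} \in v^{-1}H^*_G(pt).
\]
For closed $N$ this holds because restriction along $\iota : F \to N$ is an isomorphism after inverting $v$ \cite[III.3]{die} and $\iota^*\iota_*$ is multiplication by $e_G(\nu)$. The general case follows by doubling a compact invariant neighbourhood of the support. Since $s(F) \subset W^G$, we have $(s^*\tau)|_F = \varepsilon^l s_F^*\tau'$. So (\ref{equ:model}) becomes
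\[
SW_{\tX,\ts}(\Theta_0) = \int_F \Theta|_F\, \frac{\varepsilon^l}{e_G(\nu)}\, s_F^*\tau'.
\]
Because $\Theta$ is a lift of $\theta$, the class $\Theta|_F\, \varepsilon^l/e_G(\nu)$ equals $\pm\theta$ plus terms of degree greater than $n$ in $H^*(F)$. Those terms integrate to zero, since $\dim F = n+l$ and $s_F^*\tau'$ has degree $l$. The result now follows from (\ref{equ:down}).
\end{proof}

\section{A covering formula for Seiberg--Witten invariants}\label{sec:formula}

We keep the notation of Section \ref{sec:cover} and construct lifts of three kinds of classes. Fix $y \in X$. The gauge group of $\tX$ acts on the space of functions $\pi^{-1}(y) \to \C$ by multiplication, and $G$ acts on it by permutations. The associated bundle
\[
E = \bigoplus_{y' \in \pi^{-1}(y)} L_{y'} \to \tB
\]
is $G$-equivariant, and $E|_{\B} = L_y \otimes \C[G]$.

\begin{lemma}\label{lem:x}
The class $x$ has a lift $\Theta$ with $\Theta_0 = x^p$.
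\end{lemma}
\begin{proof}
Take $\Theta = e_G(E)$. Each $L_{y'}$ has Chern class $x$, so $\Theta_0 = x^p$. On the fixed set,
\begin{equation}\label{equ:euler}
\Theta|_{\B} = \prod_{j \in \Z_p}(x + jv) = x^p - v^{p-1}x,
\end{equation}
and $v^{p-1} = \pm\varepsilon^2$.
\end{proof}

For $\widetilde{\gamma} \in H_{\tX}$, set $\Nm(\widetilde{\gamma}) = \widetilde{\gamma} \wedge t\widetilde{\gamma} \wedge \dots \wedge t^{p-1}\widetilde{\gamma} \in \wedge^p H_{\tX}$.

\begin{lemma}\label{lem:gamma}
For any $\widetilde{\gamma} \in H_{\tX}$, the class $\pi_*\widetilde{\gamma}$ has a lift $\Theta$ with $\Theta_0 = \pm\Nm(\widetilde{\gamma})$.
\end{lemma}
\begin{proof}
Let $C$ be a cycle representing $\widetilde{\gamma}$. The map
\[
h = (h_C, h_{tC}, \dots, h_{t^{p-1}C}) : \tB \to (\R/\Z)^p
\]
is equivariant for the cyclic permutation action on the torus. Let $\omega \in H^p_G((\R/\Z)^p)$ be the image of the equivariant Thom class of the fixed point $0$, and set $\Theta = h^*\omega$. Non-equivariantly, $\omega$ is the product of the $p$ generators, so $\Theta_0 = \pm\Nm(\widetilde{\gamma})$.

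On $\B$, every component of $h$ equals $h_{\pi_*C}$, so $h$ factors through the diagonal circle. The normal representation of this circle is $\R[G]/\R$. Thus $\omega$ restricts on it to $\pm\varepsilon$ times the generator of $H^1(\R/\Z)$, and $\Theta|_{\B} = \pm\varepsilon\, \pi_*\widetilde{\gamma}$.
\end{proof}

Choose an embedded loop $\ell$ through $y$ whose class $\delta \in H_X$ satisfies $a(\delta)=1$. Its preimage $\widetilde{\ell}$ is a single $G$-invariant loop. Let $\widetilde{\delta} \in H_{\tX}$ be the class of $\widetilde{\ell}$.

\begin{lemma}\label{lem:delta}
Let $\widetilde{\beta} \in H_{\tX}$ be $G$-invariant and let $\beta = \pi_*\widetilde{\beta}$. Then $\beta\delta$ has a lift $\Theta$ with $\Theta_0 = x^{p-1}\widetilde{\beta}\widetilde{\delta}$.
\end{lemma}
\begin{proof}
By averaging, $\widetilde{\beta}$ is represented by a $G$-invariant real cycle $C$. The map $h_C$ is then invariant. Pulling back the generator gives a class $B \in H^1_G(\tB)$ with $B_0 = \widetilde{\beta}$ and $B|_{\B} = \beta$. It therefore suffices to find $\Delta \in H^{2p-1}_G(\tB)$ with
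\begin{equation}\label{equ:Delta}
\Delta_0 = x^{p-1}\widetilde{\delta}, \qquad \Delta|_{\B} = -v^{p-1}\delta,
\end{equation}
for then $\Theta = B\Delta$ has degree $2p$ and restricts to $\pm\varepsilon^2\beta\delta$.

The map $h_{\widetilde{\ell}} : \tB \to \R/\Z$ is an invariant submersion, so $Z = h_{\widetilde{\ell}}^{-1}(0)$ is an invariant, co-oriented hypersurface. It has an equivariant product neighbourhood, obtained by adding to $b$ small multiples of $\pi^*\alpha$, where $\alpha$ is a $1$-form on $X$ with $\int_\ell \alpha = 1$. So the inclusion $i : Z \to \tB$ has an equivariant Gysin map $i_*$, which is compatible with restriction to the fixed set.

At a point of $Z$, the connection $d + 2\pi i b$ on the trivial line bundle has trivial holonomy around $\widetilde{\ell}$. Its parallel sections along $\widetilde{\ell}$ thus form a line. A gauge transformation $u$ takes a parallel section $f$ to $uf$, so these lines define an equivariant line bundle $P \to Z$. Evaluation on $\pi^{-1}(y)$ embeds $P$ in $E|_Z$. Set
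\[
\Delta = i_*\, e_G(E|_Z/P).
\]
Non-equivariantly, $P$ projects isomorphically to any one summand $L_{y'}$, so $E|_Z/P$ is isomorphic to the sum of the other $p-1$ summands. Hence $\Delta_0 = x^{p-1}i_*(1) = x^{p-1}\widetilde{\delta}$.

On $\B$ we have $h_{\widetilde{\ell}} = p\,h_\ell$. So $Z$ meets $\B$ transversally in the $p$ hypersurfaces $Z_j = h_\ell^{-1}(j/p)$, $j \in \Z_p$, each of which is dual to $\delta$. Over $Z_j$, a parallel section satisfies $f(ty') = \zeta^{-j}f(y')$. Therefore $P|_{Z_j}$ is one of the $p$ eigenbundles of $t$ in $L_y \otimes \C[G]$, and each eigenbundle occurs for exactly one $j$. Using (\ref{equ:euler}), we find
\[
\Delta|_{\B} = \delta \sum_{j \in \Z_p} \prod_{k \neq j}(x+kv) = \delta\, \frac{\partial}{\partial x}\left(x^p - v^{p-1}x\right) = -v^{p-1}\delta.
\]
This proves (\ref{equ:Delta}).
\end{proof}

Multiplying these lifts together and applying Proposition \ref{prop:loc}, we obtain the covering formula.

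\begin{theorem}\label{thm:cover}
Let $m \ge 0$, let $\widetilde{\gamma}_1,\dots,\widetilde{\gamma}_k \in H_{\tX}$, and set
\[
z = \pi_*\widetilde{\gamma}_1 \wedge \dots \wedge \pi_*\widetilde{\gamma}_k, \qquad \widetilde{z} = \Nm(\widetilde{\gamma}_1) \wedge \dots \wedge \Nm(\widetilde{\gamma}_k).
\]
Then
\begin{equation}\label{equ:cover1}
SW_{\tX,\ts}(x^{pm}\,\widetilde{z}) \equiv \pm SW_{X,\s}(x^m z) \pmod p.
\end{equation}
If moreover $\widetilde{\beta} \in H_{\tX}$ is $G$-invariant and $\beta = \pi_*\widetilde{\beta}$, then
\begin{equation}\label{equ:cover2}
SW_{\tX,\ts}(x^{pm+p-1}\,\widetilde{z}\,\widetilde{\beta}\,\widetilde{\delta}) \equiv \pm SW_{X,\s}(x^m z\,\beta\,\delta) \pmod p.
\end{equation}
\end{theorem}

\begin{example}
Let $X = S^2 \times \Sigma_h$, where $\Sigma_h$ has genus $h \ge 1$. Suppose $\langle c(\s),[S^2]\rangle = 2e \neq 0$ and $n(X,\s) = 2m > 0$. Since $X$ has positive scalar curvature, $SW_{X,\s}(x^m)$ vanishes in one chamber. By the wall crossing formula \cite{ll} it equals $\pm e^h$ in the other. So the restriction to one chamber in Theorem \ref{thm:main} is necessary. The cover is $S^2 \times \Sigma_{p(h-1)+1}$, and in the non-vanishing chamber (\ref{equ:cover1}) reads $e^{p(h-1)+1} \equiv \pm e^h \pmod p$, in agreement with Fermat's little theorem.
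\end{example}

\section{Vanishing of the Seiberg--Witten invariants}\label{sec:vanish}

Assume $b_1(X)>0$. For a primitive class $a \in H^1(X;\Z)$, let $X_a \to X$ be the associated infinite cyclic cover. Then $A_a = H_1(X_a;\Q)$ is a finitely generated module over the principal ideal domain $R = \Q[t,t^{-1}]$. Let $K_a \subset H_1(X;\Q)$ be the image of its torsion submodule.

\begin{lemma}\label{lem:alex}
The following statements hold.
\begin{itemize}
\item[(1)] $K_a \subseteq \ker(a)$ and $\dim K_a = b_1(X) - 1 - \rank_R A_a$.
\item[(2)] $\rank_R A_a \ge \rho(X)$, with equality for all $a$ outside a finite union of hyperplanes.
\item[(3)] If $a \smallsmile a' \neq 0$ in $H^2(X;\Q)$ for some $a' \in H^1(X;\Q)$, then $\rho(X) \le b_1(X)-2$.
\end{itemize}
\end{lemma}
\begin{proof}
We use Milnor's exact sequence \cite{mil}
\[
H_2(X;\Q) \xrightarrow{\ \partial\ } A_a \xrightarrow{\,t-1\,} A_a \longrightarrow H_1(X;\Q) \xrightarrow{\ a\ } \Q \longrightarrow 0.
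\]
Write $A_a = R^q \oplus T$ with $T$ torsion. Then $\ker(a) \cong \Q^q \oplus T/(t-1)T$, and the second summand is $K_a$. This proves (1).

For (2), let $C_2 \to C_1 \to C_0$ be the cellular chain complex of $X^{ab}$ in low degrees. It consists of finitely generated free $\Z[H_X]$-modules, and the rational chain complex of $X_a$ is obtained from it by the substitution $\gamma \mapsto t^{a(\gamma)}$. The map $\partial_1$ has rank $1$ both before and after substitution, and the rank of $\partial_2$ cannot increase. This gives the inequality. Choose a non-zero minor $f \in \Z[H_X]$ of $\partial_2$ of the largest possible size. If $a$ is injective on the finite support of $f$, then $f$ remains non-zero after substitution, and equality holds.

For (3), the image of $\partial$ is annihilated by $t-1$, so it lies in $T$. The composite of $\partial$ with $A_a \to H_1(X;\Q)$ is, up to sign, cap product with $a$. Under the hypothesis this is non-zero, so $K_a \neq 0$. Now apply (1) and (2).
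\end{proof}

\begin{lemma}\label{lem:surface}
For each primitive $a$ there is a surface $\Sigma \subset X$ of positive genus such that $[\Sigma]$ is non-torsion, $[\Sigma]^2 \ge 0$ and $a|_\Sigma = 0$.
\end{lemma}
\begin{proof}
Let $Y$ be a regular level set of a smooth map $X \to S^1$ representing $a$. Then $a$ vanishes on $Y$ and on $X \setminus Y$.

If $H_2(Y;\Q) \to H_2(X;\Q)$ is non-zero, choose a connected surface in $Y$ whose class in $X$ is non-torsion. It has square zero, since $Y$ has trivial normal bundle.

Otherwise $H^2(X;\Q) \to H^2(Y;\Q)$ is zero. Then $H^2(X,Y;\Q) \to H^2(X;\Q)$ is onto, and by duality so is $H_2(X \setminus Y;\Q) \to H_2(X;\Q)$. As $b_+(X)>0$, there is a possibly disconnected surface in $X \setminus Y$ of positive square, and one of its components has positive square.

In either case, adding a trivial handle makes the genus positive.
\end{proof}

In what follows we extend $SW_{X,\s}$ linearly to $\mathbb{A}(X) \otimes \Q$.

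\begin{proposition}\label{prop:a}
Let $a \in H^1(X;\Z)$ be primitive. Then:
\begin{itemize}
\item[(1)] $SW_{X,\s}(x^m\gamma_1 \cdots \gamma_k)=0$ for all $m>0$, $k \ge 0$ and $\gamma_1,\dots,\gamma_k \in \ker(a)$,
\item[(2)] $SW_{X,\s}(\theta\beta)=0$ for all $\theta \in \mathbb{A}(X)$ and $\beta \in K_a$.
\end{itemize}
If $b_+(X)=1$, there is a chamber $\phi_a$ in which both statements hold.
\end{proposition}
\begin{proof}
Let $\Sigma$ be as in Lemma \ref{lem:surface}, of genus $g$, and orient it so that $\langle c(\s),[\Sigma]\rangle \le 0$. If $b_+(X)=1$, let $\phi_a$ be the chamber containing $PD[\Sigma]$ and choose $\eta$ in this chamber. This means that $\langle w(\eta),[\Sigma]\rangle > 0$.

Let $p>g$ be a prime as in Section \ref{sec:cover}. Since $a|_\Sigma=0$, the surface $\Sigma$ lifts to a surface $\widetilde{\Sigma} \subset \tX$ with the same genus and self-intersection, and $\langle c(\ts),[\widetilde{\Sigma}]\rangle = \langle c(\s),[\Sigma]\rangle$. The class $[\widetilde{\Sigma}]$ is non-torsion because it projects to $[\Sigma]$. If $b_+(\tX)=1$, then also $b_+(X)=1$ and
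\[
\langle w(\pi^*\eta),[\widetilde{\Sigma}]\rangle = \langle w(\eta),[\Sigma]\rangle > 0,
\]
so $\pi^*\eta$ lies in the chamber containing $PD[\widetilde{\Sigma}]$. In all cases, Theorem \ref{thm:adj} gives
\begin{equation}\label{equ:nil}
SW_{\tX,\ts}(x^g\,\widetilde{\theta}) = 0 \quad \text{for all } \widetilde{\theta} \in \mathbb{A}(\tX).
\end{equation}

We prove (1). We may assume the $\gamma_i$ are integral. Each is then represented by a loop which lifts to a loop in $\tX$, so $\gamma_i = \pi_*\widetilde{\gamma}_i$ for some $\widetilde{\gamma}_i \in H_{\tX}$. Since $pm \ge g$, the left side of (\ref{equ:cover1}) vanishes by (\ref{equ:nil}). So the integer $SW_{X,\s}(x^m\gamma_1\cdots\gamma_k)$ is divisible by every sufficiently large prime, and is therefore zero.

We prove (2). After scaling, $\beta$ is the image of a class $\widehat{\beta} \in H_1(X_a;\Z)$ which is annihilated in $A_a$ by a non-zero polynomial $f \in \Q[t]$. Take $p > \deg(f)+1$, and let $\widetilde{\beta} \in H_{\tX}$ be the image of $\widehat{\beta}$ under the covering $X_a \to \tX$. Then $(t-1)\widetilde{\beta}$ is annihilated by both $f$ and $1+t+\dots+t^{p-1}$. The second polynomial is irreducible and has larger degree than $f$, so the two are coprime over $\Q$. As $H_{\tX}$ is torsion-free, $\widetilde{\beta}$ is $G$-invariant.

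The group $\mathbb{A}(X)$ is spanned by the elements $x^m z$ and $x^m z\delta$, where $m \ge 0$ and $z$ is a product of integral classes in $\ker(a)$. Since $\Nm(\widetilde{\beta}) = 0$, the congruence (\ref{equ:cover1}) shows that $p$ divides $SW_{X,\s}(x^m z\beta)$. Since $pm+p-1 \ge g$, the congruence (\ref{equ:cover2}) and (\ref{equ:nil}) show that $p$ divides $SW_{X,\s}(x^m z\beta\delta)$. This holds for all large $p$, so both integers vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $b = b_1(X)$ and $\rho = \rho(X)$. Let $\mathcal{S}$ be the set of primitive classes $a$ with $\rank_R A_a = \rho$. By Lemma \ref{lem:alex}(2), $\mathcal{S}$ is not contained in a finite union of hyperplanes. If $b_+(X)=1$, it follows that for one of the two chambers $\phi$, the classes $a \in \mathcal{S}$ with $\phi_a=\phi$ span $H^1(X;\Q)$. In this case we work in the chamber $\phi$ and replace $\mathcal{S}$ by this subset. So in all cases $\mathcal{S}$ spans $H^1(X;\Q)$, and Proposition \ref{prop:a} holds for every $a \in \mathcal{S}$.

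Suppose $SW_{X,\s}(x^m z) \neq 0$ with $z$ of degree $k$. Then $w = SW_m(X,\s)$ is a non-zero element of $\wedge^{b-k}H_1(X;\Q)$.

We claim that $m>0$ implies $k=b$. Let $a \in \mathcal{S}$, choose $\delta$ with $a(\delta)=1$, and write $w = w' + \delta \wedge w''$ with $w',w'' \in \wedge^*\ker(a)$. For $z' \in \wedge^k\ker(a)$ we have $z' \wedge w' = 0$, because $\ker(a)$ has dimension $b-1$. So Proposition \ref{prop:a}(1) gives $z' \wedge w''=0$ for all such $z'$, and hence $w''=0$. In other words, the contraction of $w$ with $a$ vanishes. Since $\mathcal{S}$ spans, $w$ has degree zero. This proves the claim.

If $\rho = b-1$ we are done: either $k=b$, which is alternative (2), or $k \le \rho$ and $m=0$.

Suppose $\rho \le b-2$, and let $K = \sum_{a \in \mathcal{S}} K_a$. By Lemma \ref{lem:alex}(1), each $K_a$ has dimension $b-1-\rho>0$. In particular $K \neq 0$, so some $a \in \mathcal{S}$ does not vanish on $K$. As $K_a \subseteq K \cap \ker(a)$, we get $\dim K \ge b-\rho$. Proposition \ref{prop:a}(2) says that $\beta \wedge w=0$ for all $\beta \in K$. Hence $w$ is divisible by the product of a basis of $K$, and $b-k \ge b-\rho$. Thus $k \le \rho < b$, and $m=0$ by the claim.
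\end{proof}

\section{Spin structures and further consequences}\label{sec:cons}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
If $b_1(X)=0$, then $SW_m(X,\s)$ can be non-zero only in degree zero, that is, when $2m = d(X,\s)$. If $b_1(X)>0$ and $m>0$, Theorem \ref{thm:main} shows that $SW_{X,\s}(x^m z)$ can be non-zero only when $z$ has degree $b_1(X)$. This again means that $SW_m(X,\s)$ has degree zero, and it excludes $z=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spin}]
For a spin structure, the integral invariants are independent of the chamber \cite[Lemma 3.4]{bar}, so Theorem \ref{thm:main} applies without qualification. Also, $SW_m(X,\s)=0$ for odd $m$ by charge conjugation \cite[Lemma 3.5]{bar}.

Suppose $m>0$ and $SW_m(X,\s) \neq 0$. Then either $b_1(X)=0$, or alternative (2) of Theorem \ref{thm:main} holds and $\rho(X) = b_1(X)-1$. In both cases
\[
2m = d(X,\s) = -\frac{\sigma(X)}{4} - b_+(X) - 1.
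\]
Since $m$ is even and $16$ divides $\sigma(X)$, we get $b_+(X) \equiv 3 \pmod 4$. If $b_+(X)=3$, then $\sigma(X) \ge -16$ by Furuta's theorem \cite{fur}, which contradicts $m>0$. This proves (1).

Under the hypothesis of (2), Theorem \ref{thm:main} shows that $SW_0(X,\s) \neq 0$ implies $n(X,\s) \le \rho(X)$. This is the stated inequality.
\end{proof}

The $4$-torus and the Kodaira and hyperelliptic surfaces of \cite[Example 1.2]{bar} have $\rho=0$ and $SW_0 \neq 0$. Each of them gives equality in Theorem \ref{thm:spin}(2).

\begin{proof}[Proof of Corollary \ref{cor:bound}]
The statement about cup products is Lemma \ref{lem:alex}(3). In alternative (2) of Theorem \ref{thm:main} we have $d(X,\s)=2m$. Since $(c(\s)^2-\sigma(X))/4$ is even, this forces $b_+(X)$ to be odd. So either hypothesis excludes alternative (2), and parts (1) and (2) follow.

Suppose the inequality in (3) fails. As $c(\s)$ is characteristic, we can orient $\Sigma$ so that $[\Sigma]^2 - \langle c(\s),[\Sigma]\rangle \ge 2g$. By Theorem \ref{thm:rel}, $\s' = \s - PD[\Sigma]$ is basic. But
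\[
n(X,\s') = n(X,\s) + [\Sigma]^2 - \langle c(\s),[\Sigma]\rangle \ge 2g > \rho(X),
\]
which contradicts (2).
\end{proof}

\begin{lemma}\label{lem:reduce}
Let $b_+(X)>1$. There is a $4$-manifold $X_0$ with $b_1(X_0)=0$ and $b_+(X_0)=b_+(X)$, and a spin$^c$-structure $\s_0$ on it, such that $SW_{X,\s}(x^m\, vol) = \pm SW_{X_0,\s_0}(x^m)$ for all $m$.
\end{lemma}
\begin{proof}
If $b_1(X)>0$, do surgery on an embedded loop which represents a primitive element of $H_X$. This lowers $b_1$ by one and preserves $b_+$, and $\s$ extends over the surgery. The belt sphere is null-homologous, because some closed oriented hypersurface has intersection number $1$ with the loop. Surgery on the belt sphere recovers $X$. Now apply Theorem \ref{thm:surgery} and repeat.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $0 \le k \le \rho < b$, and let $F_j$ denote the free group of rank $j$. By \cite{gom} there is a closed symplectic $4$-manifold $Z$ with $b_+(Z)>1$ and $\pi_1(Z) = \Z^{b-\rho} * F_{\rho-k}$. Its canonical spin$^c$-structure has invariant $\pm 1$ in dimension zero \cite{tau1}. Let $X = Z \# k(S^1 \times S^3)$, so that $\pi_1(X) = \Z^{b-\rho} * F_\rho$ and $b_1(X)=b$. The Alexander module of $\Z^{b-\rho}$ is zero. Each further free factor $\Z$ adds a $1$-cell without changing the ranks of the boundary maps, so $\rho(X)=\rho$. By Theorem \ref{thm:surgery}, applied to unknotted spheres, the invariant of $X$ is $\pm 1$ on the product of the $k$ new circles. In the same way, $K3 \# b(S^1 \times S^3)$ realises alternative (2) with $m=0$. This proves (1).

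If alternative (2) occurs with $m>0$, then Lemma \ref{lem:reduce} produces a counterexample to the simple type conjecture with $b_1=0$. Conversely, if $X_0$ is such a counterexample, then $X_0 \# b(S^1 \times S^3)$ realises alternative (2) with $m>0$, by Theorem \ref{thm:surgery}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mod2}]
By Corollary \ref{cor:simple} we may assume $2m = d(X,\s)$. Then $b_+(X)$ is odd, so $b_+(X) \equiv 3 \pmod 4$. By Lemma \ref{lem:reduce}, $SW_m(X,\s) = \pm SW_{X_0,\s_0}(x^m)$, where $b_1(X_0)=0$ and $b_+(X_0) \equiv 3 \pmod 4$. For such a manifold the invariants of positive-dimensional moduli spaces are even, by \cite[Corollary 3.6, Theorem 3.7]{bf} or \cite[Corollary 1.4]{kny}.
\end{proof}

\end{document}
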